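\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,geometry,enumerate}
\usepackage[round]{natbib}

\DeclareMathOperator*{\argmin}{argmin}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\osc}{osc}
\newcommand{\R}{\mathbb{R}}
\newcommand{\tO}{\widetilde{O}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\title{Inference for non-stationary time series quantile regression with a monotone link: the $n^{4/9}$ rate and its limit law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study quantile regression in which the conditional quantile is an unknown increasing function of a linear index, and the check loss is minimized subject only to inequality constraints. The predictors and the error distributions may be non-stationary. We show that the estimated coefficients converge at the exact rate $n^{4/9}$ to the minimizer of a rough Gaussian field with quadratic drift, and that the likelihood ratio statistic grows like $n^{1/9}$. The same theorem holds for least squares. It gives a negative answer to the open question of whether the least squares estimator in the monotone single index model is root-$n$ consistent. We further show that estimators computed at different quantile levels are asymptotically independent, and we obtain asymptotically exact confidence intervals that need no bandwidth, block size or variance estimate.
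\end{abstract}

\section{Introduction}
The regression quantiles of \citet{KB1978} describe how predictors act on each part of the distribution of a response. Prior knowledge about these effects often takes the form of inequalities. \citet{KN2005} gave algorithms for imposing them, and \citet{P2019} derived the limit of the constrained quantile process for independent data. Building on \citet{Z2015}, \citet{SZ2024} treated the piecewise locally stationary time series of \citet{Z2013}. Their inference rests on three facts: the loss is asymptotically quadratic at the scale $n^{-1/2}$, the constrained estimator is asymptotically a projection of a Gaussian vector, and the likelihood ratio statistic is bounded in probability.

These works take the linear form of the quantile function as given. Subject knowledge, however, usually supplies only the inequalities. Economic theory says that demand falls as the price rises, but it does not say on which scale the relation is linear. Keeping the linear index and replacing the functional form by an order restriction leads to the model
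\begin{equation}\label{model}
y_i=G(z_i+w_i^\top\beta_0)+\epsilon_i,\quad i=1,\ldots,n,
\end{equation}
where $z_i\in\R$ and $w_i\in\R^p$ are predictors, $G$ is an unknown increasing function, and the $\tau$th conditional quantile of $\epsilon_i$ is 0. The coefficient of $z_i$ is set to 1 for identification. The natural estimator minimizes the check loss jointly over $\beta$ and all non-decreasing links. For each $\beta$ this is a quantile regression with $n-1$ inequality constraints, and it involves no smoothing parameter.

The convergence rate of estimators of this type has been an open problem, even for independent data and squared loss. \citet{C1983} proposed one for binary responses and proved its consistency. For current status data, \citet{MVW1999} obtained the rate bound $n^{-1/3}$. \citet{BDJ2019} proved the same bound for least squares in model \eqref{model} and observed faster convergence in simulations, and an unpublished manuscript of \citet{T2008} put forward the exponent $9/20$. Root-$n$ consistent estimators can be built from other criteria, such as smoothed losses \citep{KX2012} or score equations \citep{GH2018,BGH2019}. To the best of our knowledge, neither the exact rate nor the limiting distribution of the loss minimizer itself has been found; see \citet{BG2021} for a discussion of the problem.

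In this paper we determine both, for the check loss and for the squared loss. The rate is $n^{4/9}$. The limit is the minimizer of a Gaussian field with a quadratic drift, and for $p=1$ without constraints on $\beta$ it has Chernoff's distribution. Each of the three facts above fails. The profile loss is not asymptotically quadratic, constraints on $\beta$ do not act through a projection, and the likelihood ratio statistic diverges under the null hypothesis.

The reason is that the profile loss is an integral of maximum score criteria \citep{M1975}, one for each value of the link. Each has the cube root behavior studied by \citet{KP1990}, and about $n^{1/3}$ of them are effectively independent. The main difficulty is that a change of $\beta$ by $n^{-4/9}$ is far smaller than the natural scale $n^{-1/3}$ of a single criterion. Its effect is governed by the shape of a Brownian path in a vanishing neighborhood of its minimum. We analyze this by magnifying the path at the minimum, an idea used by \citet{AGP1995} to study discretization errors.

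The same analysis shows that different quantile levels use different Brownian minima. The corresponding estimators are therefore asymptotically independent, although their scores are correlated. Combined with the convex hull method of \citet{KBW2024}, this gives confidence intervals without estimating any nuisance quantity.

Our conditions allow serial dependence and abrupt or smooth changes in the predictors and in the scale and shape of the errors. They require the responses to be independent given these quantities. Hence, unlike \citet{SZ2024}, we do not cover lagged responses or serially correlated error signs.

Section 2 describes the estimator and the data generating mechanism. Section 3.1 gives the limit theory and Section 3.2 the confidence intervals. The regularity conditions are collected in Section 4, and all proofs are in the Appendix.

\section{Preliminaries}
\subsection{Settings}
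We treat two losses together. In the \emph{quantile case}, $\rho(e)=e\psi(e)$ with $\psi(e)=\tau-I(e<0)$, and $\sigma^2=\tau(1-\tau)$. In the \emph{least squares case}, $\rho(e)=e^2/2$, $\psi(e)=e$, and the errors have mean 0 and variance $\sigma^2$. The dimension $p\geq1$ is fixed. The coefficients may be subject to linear inequalities, so that $\beta_0\in Q$ for a closed convex polyhedron $Q$, possibly $\R^p$. Let $\mathcal{C}$ be the tangent cone of $Q$ at $\beta_0$, and assume $\mathcal{C}\neq\{0\}$. Define
\begin{equation}\label{est}
L_n(\beta)=\min_{g\text{ non-decreasing}}\sum_{i=1}^n\rho\{y_i-g(z_i+w_i^\top\beta)\},\qquad
\hat\beta_n\in\argmin_{\beta\in Q}L_n(\beta).
\end{equation}
The function $L_n$ depends on $\beta$ only through the ordering of the indices, so the minimum is attained. Our results hold for any measurable choice of minimizer. The likelihood ratio statistic at the true value is $T_n^{LR}=L_n(\beta_0)-L_n(\hat\beta_n)$.

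Write $s_i=z_i+w_i^\top\beta_0$. We assume that the predictors are bounded, and rescale them so that $s_i$ ranges over $[0,1]$ and $|w_i|\leq1$.

\subsection{Non-stationary Predictors and Errors}
Let $\mathcal{G}$ be a $\sigma$-field generated by all the predictors and by any unobserved processes, such as volatilities, that govern the error distributions. Given $\mathcal{G}$, the responses are independent but need not be identically distributed. In the quantile case, let $a_i$ be the conditional density of $\epsilon_i$ at 0. In the least squares case, let $a_i=1$.

The leading example is a piecewise locally stationary process \citep{Z2013},
\begin{equation}\label{pls}
(s_i,w_i,a_i)=\Phi(i/n,\mathcal{G}_i),\qquad \mathcal{G}_i=(\ldots,\eta_{i-1},\eta_i),
\end{equation}
where the $\eta_i$ are i.i.d. and the filter $\Phi(t,\cdot)$ changes smoothly in $t$ between finitely many break points. Only two time averages enter the limit: the average density $\pi(s,w)$ of $(s_i,w_i)$, and the same density weighted by $a_i$, denoted by $\pi_a(s,w)$. They are defined precisely in Condition (C3). Put
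\begin{gather*}
f(s)=\int\pi(s,w)\,dw,\qquad \nu_s(dw)=\frac{\pi(s,w)}{f(s)}\,dw,\qquad \bar a(s)=\frac{1}{f(s)}\int\pi_a(s,w)\,dw,\\
\bar w(s)=\frac{\int w\,\pi_a(s,w)\,dw}{\bar a(s)f(s)},\qquad V(s)=\int\{w-\bar w(s)\}\{w-\bar w(s)\}^\top\pi_a(s,w)\,dw .
\end{gather*}

\section{Methodology and Theoretical Results}
\subsection{The Estimator and the Likelihood Ratio Statistic}
For $c\in\R$ and $x\in[-\infty,\infty]$, define
\[
S_c(\beta,x)=\sum_{i=1}^n\psi(y_i-c)\{I(z_i+w_i^\top\beta\leq x)-I(G(s_i)\leq c)\},\qquad M_c(\beta)=\min_xS_c(\beta,x).
\]
We start from the level set representation of isotonic regression, which is well known; see for instance \citet{JMZ2022}.

\begin{lemma}\label{levels}
For every $\beta$, $L_n(\beta)=\sum_{i=1}^n\rho(\epsilon_i)+\int_{\R}M_c(\beta)\,dc$.
\end{lemma}

Lemma \ref{levels} gives an informal explanation of the rate. Let $\Delta=\beta-\beta_0$. Moving from $\beta_0$ to $\beta$ carries about $n|\Delta|$ observations across the optimal threshold $x$, so $M_c$ changes by a random amount of order $(n|\Delta|)^{1/2}$. These changes decorrelate when $c$ moves by $n^{-1/3}$, so their integral is of order $n^{1/3}|\Delta|^{1/2}$. The expected loss grows like $n|\Delta|^2$, and the two terms balance at $|\Delta|=n^{-4/9}$. The usual score term $n^{1/2}|\Delta|$ is negligible at this scale, but only by the factor $n^{-1/18}$. This may be why simulations have been inconclusive.

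We now define the limit. Let $X$ be a two-sided Bessel process, meaning that $\{X(x)\}_{x\geq0}$ and $\{X(-x)\}_{x\geq0}$ are independent three-dimensional Bessel processes started at 0. For a probability measure $\nu$ on the unit ball of $\R^p$, let $W$ be a Gaussian white noise on $\R\times\R^p$ with intensity $ds\,\nu(dw)$, independent of $X$. Put
\begin{gather}
R(x,u)=\int\Big\{I(s+w^\top u\leq x)-\int I(s+w'^\top u\leq x)\,\nu(dw')\Big\}W(ds,dw),\label{resid}\\
Y_\nu(u)=\min_{x\in\R}\Big\{\int X(x-w^\top u)\,\nu(dw)+R(x,u)\Big\},\qquad K_\nu(u,v)=E\{Y_\nu(u)Y_\nu(v)\}.\label{Ynu}
\end{gather}
For a two-sided Brownian motion $B_0$, let $T_t=\argmin_x\{B_0(x)+(x-t)^2/2\}$ be the process of \citet{G1985}, and let $\Gamma=\int_{\R}\pr(T_t=T_0)\,dt$. The Appendix shows that $Y_\nu(u)$ has mean 0 and finite moments, and that $0<\Gamma<\infty$. Define
\begin{gather*}
H=\int_0^1G'(s)^2V(s)\,ds,\\
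\Sigma(u,v)=\Gamma\sigma^{8/3}\int_0^1\Big\{\frac{G'(s)^2f(s)}{\bar a(s)}\Big\}^{2/3}K_{\nu_s}(u,v)\,ds .
\end{gather*}
Let $\mathbb{Z}$ be a continuous centered Gaussian field on $\R^p$ with covariance $\Sigma$, and put $\mathbb{L}(u)=\mathbb{Z}(u)+u^\top Hu/2$. We write $\Rightarrow$ for convergence in distribution.

\begin{theorem}\label{main}
Assume Conditions (C1)--(C4) of Section 4. In both the quantile and the least squares case, the following hold.

(i) $n^{-1/9}\{L_n(\beta_0+n^{-4/9}u)-L_n(\beta_0)\}\Rightarrow\mathbb{L}(u)$ in the topology of uniform convergence on compact sets. The field $\mathbb{Z}$ has stationary increments, and $\Sigma(bu,bu)=|b|\Sigma(u,u)>0$ for $b\neq0$ and $u\neq0$.

(ii) Almost surely $\mathbb{L}$ has a unique minimizer $\hat u$ on $\mathcal{C}$, $\hat u\neq0$, and $\mathbb{L}(\hat u)<0$. Moreover,
\[
n^{4/9}(\hat\beta_n-\beta_0)\Rightarrow\hat u,\qquad n^{-1/9}T_n^{LR}\Rightarrow-\mathbb{L}(\hat u).
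\]

(iii) If $\mathcal{C}=\R^p$, then $\hat u$ is symmetric about 0 and has a Lebesgue density. If also $p=1$, then $\hat u$ is distributed as $\{4\Sigma(1,1)/H^2\}^{1/3}\argmin_x\{B_0(x)+x^2\}$.
\end{theorem}

Since $\hat u\neq0$, the rate is exact, and $n^{1/2}|\hat\beta_n-\beta_0|\to\infty$ in probability. This is true even when $\beta_0$ is a vertex of $Q$, where the constrained estimator of a linear model equals $\beta_0$ with positive limiting probability. Part (ii) also shows that a likelihood ratio test with bounded critical values, such as chi-squared or chi-bar-squared quantiles, rejects a true hypothesis with probability tending to 1.

\subsection{Confidence Intervals without Smoothing Parameters}
The law of $\hat u$ depends on $G'$, on the error densities and on the conditional laws $\nu_s$, which makes it hard to estimate. Its symmetry is enough for inference, provided that we have several independent estimators. We obtain them in one of two ways, always with $Q=\R^p$.

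\begin{enumerate}[Step 1:]
\item Choose an integer $k\geq2$. The confidence level will be $1-2^{1-k}$, which is $96.9\%$ for $k=6$.
\item Compute $\hat\beta_{n,1},\ldots,\hat\beta_{n,k}$ from \eqref{est} by one of the following methods.
\begin{enumerate}[(a)]
\item Use the whole sample at $k$ distinct quantile levels $\tau_1,\ldots,\tau_k$.
\item Use one loss on $k$ consecutive time segments of equal length.
\end{enumerate}
\item For a vector $e\neq0$, report $\mathcal{I}_n=[\min_je^\top\hat\beta_{n,j},\ \max_je^\top\hat\beta_{n,j}]$.
\end{enumerate}

Method (b) is that of \citet{KBW2024}. Method (a) does not split the sample. It requires the $k$ quantiles to share the index $\beta_0$, each with its own link, as they do in transformation models.

\begin{theorem}\label{ci}
For method (a), assume (C1)--(C4) at each level $\tau_j$, with the same $\beta_0$ and $\mathcal{G}$. For method (b), assume (C1)--(C2), and (C3)--(C4) on each segment. Then

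(i) the vectors $n^{4/9}(\hat\beta_{n,j}-\beta_0)$, $j=1,\ldots,k$, converge jointly to independent limits;

(ii) $\pr(e^\top\beta_0\in\mathcal{I}_n)\to1-2^{1-k}$, and the length of $\mathcal{I}_n$ is $O_p(n^{-4/9})$.
\end{theorem}

For method (a), part (i) has no counterpart in linear quantile regression, where estimators at nearby levels are almost perfectly correlated. We do not bound the speed of this convergence, which may be slow.

\section{Regularity Conditions}
Below, $C$ denotes a finite positive constant whose value can vary, and $\omega=\omega_n$ is a deterministic sequence with $\omega\geq\log^4n$ and $\omega=n^{o(1)}$. Let $\mathcal{A}$ be the class of intersections of at most $2p+4$ open or closed half-spaces of $\R^{p+1}$. Write $N(A)=\sum_iI\{(s_i,w_i)\in A\}$ and $d(s)=\min(s,1-s)$.

\begin{enumerate}[({C}1)]
\item In the quantile case, the $\epsilon_i$ are independent given $\mathcal{G}$, their conditional $\tau$th quantiles are 0, their conditional densities are $C$-Lipschitz, and $1/C\leq a_i\leq C$. In the least squares case, the $\epsilon_i$ are i.i.d., sub-Gaussian and independent of $\mathcal{G}$, with mean 0 and variance $\sigma^2>0$. In both cases, $\pr(\max_i|y_i|\leq\omega)\to1$.

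\item On $[0,1]$, the derivative $G'$ is Lipschitz and $G'\geq1/C$.

\item There are non-random functions $\pi$ and $\pi_a$ on $[0,1]\times\{|w|\leq1\}$, with $0\leq\pi\leq C$ and $\pi/C\leq\pi_a\leq C\pi$, such that with probability tending to 1, for all $A\in\mathcal{A}$,
\[
\Big|N(A)-n\int_A\pi\Big|+\Big|\sum_{i=1}^na_iI\{(s_i,w_i)\in A\}-n\int_A\pi_a\Big|\leq\omega\Big\{\Big(n\int_A\pi\Big)^{1/2}+1\Big\}.
\]

\item For some $\kappa\geq0$, $d(s)^\kappa/C\leq f(s)\leq Cd(s)^\kappa$ on $(0,1)$. For $|s'-s|\leq d(s)/2$,
\[
\int\{|\pi(s',w)-\pi(s,w)|+|\pi_a(s',w)-\pi_a(s,w)|\}\,dw\leq Cf(s)\frac{|s'-s|}{d(s)}.
\]
\end{enumerate}

The bound on $\max_i|y_i|$ in (C1) holds for a suitable $\omega$ if every moment of $y_i$ is uniformly bounded. Condition (C4) lets the density of the index vanish at the ends of its range, as it usually does, so no trimming is needed in \eqref{est}. It holds, for example, if $\pi$ and $\pi_a$ are Lipschitz and bounded away from 0 on an ellipsoid and vanish outside it, with $\kappa=p/2$. Since $\pi_a(s,\cdot)$ is a Lebesgue density with positive mass, $H$ is positive definite. Condition (C3) is the only restriction on the temporal dependence of the predictors. The next result verifies it for \eqref{pls}, and hence also for i.i.d. data.

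\begin{proposition}\label{design}
In \eqref{pls}, suppose $\sup_t\|\Phi(t,\mathcal{G}_j)-\Phi(t,\mathcal{G}_j^*)\|_2=O(\chi^j)$ for some $\chi<1$, where $\mathcal{G}_j^*$ is $\mathcal{G}_j$ with $\eta_0$ replaced by an independent copy. Writing $\Phi(t,\mathcal{G}_0)=(s,w,a)$, suppose that $1/C\leq a\leq C$ and that $(s,w)$ has a density $\pi^t\leq C$. Put $\pi_a^t=E(a\mid s,w)\pi^t$. If $t\mapsto(\pi^t,\pi_a^t)$ is piecewise Lipschitz in $L^1$, then (C3) holds with $\pi=\int_0^1\pi^t\,dt$ and $\pi_a=\int_0^1\pi_a^t\,dt$.
\end{proposition}

\appendix
\section*{Appendix}
\setcounter{lemma}{0}\renewcommand{\thelemma}{A\arabic{lemma}}
\setcounter{proposition}{0}\renewcommand{\theproposition}{A\arabic{proposition}}

We use the following published results.
\begin{enumerate}[({F}1)]
\item Given the time at which a Brownian motion attains its minimum on a compact interval, the two paths seen from the minimum are independent Brownian meanders \citep{D1984}. A meander of length $l$ has density $C_0l^{1/2}/X(l)$, with $C_0$ an absolute constant, with respect to the Bessel process on $[0,l]$ \citep{I1984}. The $L^2$ norm of this density is finite and does not depend on $l$.
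\item Almost surely, $X(x)/|x|^{3/5}\to\infty$ as $x\to0$, and $X(x)/|x|^{2/5}\to\infty$ as $|x|\to\infty$ \citep{DE1951}.
\item Almost surely, the convex hull of a planar Brownian path on a compact interval has no corners \citep{CHM1989}.
\item Let $S_j$, $j\leq n$, be the partial sums of independent centered variables that are uniformly bounded, or i.i.d. and sub-Gaussian. They can be coupled with a Brownian motion $B$ so that $\max_j|S_j-B(\var S_j)|\leq C_k\log n$ with probability $1-O(n^{-k})$, for every $k$ \citep{S1984}. For i.i.d. uniform $U_i$, the sums $\sum_{i\leq j}\{\tau-I(U_i<\tau)\}$ can be coupled with a Kiefer process in the same sense, uniformly in $j\leq n$ and $\tau$, with error $C_k\log^2n$ \citep{KMT1975}.
\end{enumerate}

\begin{proof}[Proof of Lemma \ref{levels}]
We have $\rho(y-b)-\rho(y-b_0)=\int\psi(y-c)\{I(b\leq c)-I(b_0\leq c)\}\,dc$. For non-decreasing $g$, the set $\{i:g(z_i+w_i^\top\beta)\leq c\}$ has the form $\{i:z_i+w_i^\top\beta\leq x\}$. Hence $L_n(\beta)$ is at least the right side of the lemma. Because $\psi(y_i-c)$ is non-increasing in $c$, the largest set $A_c$ of this form that attains $M_c(\beta)$ grows with $c$. It is empty for $c<\min_iy_i$ and contains every $i$ for $c>\max_iy_i$. The fitted values $\inf\{c:i\in A_c\}$ are therefore non-decreasing in the index, and they give equality.
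\end{proof}

\subsection*{A Gaussian model}
Let $\nu$, $W$ and $R$ be as in \eqref{resid}, and let $\alpha\in[1/C,C]$. Define
\begin{gather*}
B(x,u)=\int\{I(s+w^\top u\leq x)-I(s\leq0)\}W(ds,dw),\qquad
m_t(u)=\min_x\{B(x,u)+\alpha(x-t)^2/2\},\\
Y_t^\delta(u)=\delta^{-1/2}\{m_t(\delta u)-m_t(0)\},\qquad
\bar Y(u)=L^{-1/2}\int_0^LY_t^\delta(u)\,dt ,
\end{gather*}
for $\delta>0$ and $L\geq1$.

\begin{lemma}\label{gauss}
(i) $E\bar Y(u)=0$. For $q\geq2$ and $\delta|u-v|\leq1$, $\|\bar Y(u)-\bar Y(v)\|_q\leq C_q|u-v|^{1/2}$, uniformly in $\nu,\alpha,\delta,L$.

(ii) If $\delta\to0$, $L\to\infty$, $\alpha\to\alpha_0$ and $\nu\to\nu_0$ in total variation, then $E\{\bar Y(u)\bar Y(v)\}\to\Gamma\alpha_0^{-2/3}K_{\nu_0}(u,v)$.

(iii) In (ii), let $\bar Y'$ be defined from $W'=\varrho W+(1-\varrho^2)^{1/2}W''$ and $\alpha'\to\alpha_0'$, where $W''$ is an independent copy of $W$ and $|\varrho|<1$ is fixed. Then $E\{\bar Y(u)\bar Y'(v)\}\to0$.
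\end{lemma}

\begin{proof}
For each $u$, $B(\cdot,u)-B(0,u)$ is a two-sided Brownian motion. With $B_0=B(\cdot,0)$,
\begin{equation}\label{decomp}
B(x,u)=\int B_0(x-w^\top u)\,\nu(dw)+R(x,u).
\end{equation}
The field $R$ is independent of $B_0$ and stationary in $x$, and $\delta^{-1/2}R(\delta x,\delta u)$ has the law of $R$. Also $\var R(x,u)\leq|u|$ and $\var\{R(x,u)-R(x',u)\}\leq|x-x'|$.

(i) For $k\in\{1,2,\ldots,\infty\}$, define $Y_t^{\delta,k}$ like $Y_t^\delta$, with both minima restricted to $|x-t|\leq k$. It has mean 0 and is stationary in $t$. The shear $(s,w)\mapsto(s+\delta w^\top v,w)$ preserves the law of $W$, so
\begin{equation}\label{shear}
\{Y_t^{\delta,k}(u)-Y_t^{\delta,k}(v)\}_t\overset{d}{=}\{Y_t^{\delta,k}(u-v)\}_t .
\end{equation}
By the reflection principle, any one of the restricted minimizers, say $T$, satisfies
\begin{equation}\label{tail}
\pr(|T-t|\geq j)\leq Ce^{-j^3/C}.
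\end{equation}

Write $\osc_\varepsilon(T)=\sup_{|x|\leq\varepsilon}|B_0(T+x)-B_0(T)|$ for $\varepsilon\leq1$. If $T$ minimizes $B_0$ on a fixed unit interval, then (F1), the Cauchy--Schwarz inequality and the independence of the increments outside the interval give $\|\osc_\varepsilon(T)\|_q\leq C_q\varepsilon^{1/2}$. Next let $T^{(j)}$ minimize $B_0(x)+\alpha(x-t)^2/2$ on $[t+j,t+j+1]$. Removing the drift on $[t+j-1,t+j+2]$ by the Cameron--Martin formula gives $\|\osc_\varepsilon(T^{(j)})\|_{2q}\leq\varepsilon^{1/2}\exp\{C_q(1+j^2)\}$. The minimizer $T$ on $|x-t|\leq k$ is one of the $T^{(j)}$. H\"older's inequality and \eqref{tail} therefore give $\|\osc_\varepsilon(T)\|_q\leq C_q\varepsilon^{1/2}$, uniformly in $k$.

Evaluating \eqref{decomp} at this $T$ shows that $\delta^{1/2}Y_t^{\delta,k}(u)\leq\osc_{\delta|u|}(T)+|R(T,\delta u)|$. By \eqref{shear}, $-Y_t^{\delta,k}(u)$ has the law of $Y_t^{\delta,k}(-u)$. Hence $\|Y_t^{\delta,k}(u)\|_q\leq C_q|u|^{1/2}$ for $\delta|u|\leq1$. Using \eqref{tail} again,
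\begin{equation}\label{finite}
\|Y_t^\delta(u)-Y_t^{\delta,k}(u)\|_q\leq C_q|u|^{1/2}e^{-k^3/C_q}.
\end{equation}
The variable $Y_t^{\delta,k}(u)$ depends only on $W$ in $\{|s-t|\leq k+1\}$. With $Y_t^{\delta,0}=0$, the Marcinkiewicz--Zygmund inequality gives
\[
\Big\|\int_0^L\{Y_t^{\delta,k}(u)-Y_t^{\delta,k-1}(u)\}\,dt\Big\|_q\leq C_q(Lk|u|)^{1/2}e^{-k^3/C_q}.
\]
Summing over $k$ and applying \eqref{shear} proves (i).

(ii) and (iii). By \eqref{finite}, $|E\{Y_0^\delta(u)Y_t^\delta(v)\}|\leq Ce^{-|t|^3/C}$ for fixed $u,v$, and the same holds with $Y_t'^{\delta}(v)$ as the second factor. Let $T_t$ now minimize $B_0(x)+\alpha_0(x-t)^2/2$, and define $T_t'$ from $B_0'$ and $\alpha_0'$. Brownian scaling gives $\int\pr(T_t=T_0)\,dt=\Gamma\alpha_0^{-2/3}$. By stationarity and dominated convergence, it suffices to prove that, for each $t$,
\begin{equation}\label{goal}
E\{Y_0^\delta(u)Y_t^\delta(v)\}\to\pr(T_t=T_0)K_{\nu_0}(u,v),\qquad E\{Y_0^\delta(u)Y_t'^{\delta}(v)\}\to0 .
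\end{equation}

We first localize. By (F1), (F2) and the Cameron--Martin formula on rational intervals, almost surely
\begin{equation}\label{growth}
B_0(T_t+x)-B_0(T_t)\geq|x|^{3/5}\quad\text{for all small }|x| .
\end{equation}
Thus $T_t=T_I$ for some random rational interval $I$, which can be taken arbitrarily short; here $T_I$ denotes the minimizer of $B_0$ on $I$. It also follows from \eqref{growth} that $T_t=T_0$ for all small $|t|$, so $\Gamma>0$, while \eqref{tail} gives $\Gamma<\infty$. On compact sets, $B(\cdot,\delta u)-B_0=O_p\{(\delta\log\delta^{-1})^{1/2}\}$ uniformly. By \eqref{tail} and the uniqueness of $T_t$, the minimizers in $m_t(\delta u)$ and $m_t(0)$ are $T_t+o_p(1)$. By \eqref{growth}, they are then within $\delta^{3/4}$ of $T_t$ with probability tending to 1. The parabola varies by $o_p(\delta^{1/2})$ over this distance. Therefore
\begin{equation}\label{zoom}
Y_t^\delta(u)=\hat Y(T_t,u)+o_p(1),\qquad\hat Y(T,u)=\delta^{-1/2}\min_{|x-T|\leq\delta^{3/4}}\{B(x,\delta u)-B_0(T)\}.
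\end{equation}

Next fix $I$ and an event $\mathcal{E}\in\sigma(B_0,B_0')$ of positive probability. Note that $R$ is independent of $(B_0,B_0')$. By (F1), the path $B_0(T_I+\cdot)-B_0(T_I)$ given $\mathcal{E}$ coincides near 0 with a process whose law is absolutely continuous with respect to that of $X$. The density of the restriction of this process to $[-\varepsilon,\varepsilon]$ is a reverse martingale. It converges to 1 in $L^1$ as $\varepsilon\to0$, because the germ $\sigma$-field of $X$ is trivial. Thus, given $\mathcal{E}$, the path on $[-2\delta^{3/4},2\delta^{3/4}]$ is within $o(1)$ of $X$ in total variation. By \eqref{decomp} and scaling, the finite-dimensional laws of $\hat Y(T_I,\cdot)$ given $\mathcal{E}$ are within $o(1)$ of those of \eqref{Ynu} with the minimum restricted to $|x|\leq\delta^{-1/4}$.

All moments of $\sup_{j\leq x\leq j+1}|R(x,u)|$ are bounded uniformly in $j$ and $\nu$. By (F2), the minimum in \eqref{Ynu} is therefore attained at a point that is tight uniformly in $\nu$. The process being minimized converges weakly on compact sets as $\nu\to\nu_0$. Hence $\hat Y(T_I,\cdot)\Rightarrow Y_{\nu_0}$ given $\mathcal{E}$, in finite-dimensional distributions.

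Now let $I$ and $I'$ be disjoint closed intervals. For small $\delta$, the variables $\hat Y(T_I,u)$ and $\hat Y(T_{I'},v)$ depend on the noise on opposite sides of a separating point. The same is true if the second variable is built from $W'$. Given the intersection of two events determined by the increments of $(B_0,B_0')$ on the two sides, they are independent and converge as above. Finite disjoint unions of such intersections approximate every event in $\sigma(B_0,B_0')$. So given any $\mathcal{E}$, the two variables converge to independent limits with the laws of $Y_{\nu_0}(u)$ and $Y_{\nu_0}(v)$.

Partition $\{T_0=T_t\}$ into countably many events on which $T_0=T_t=T_I$ for a fixed $I$. Partition its complement into countably many events on which $T_0=T_I$ and $T_t=T_{I'}$ for fixed disjoint $I,I'$. The moment bounds in (i) give uniform integrability. In particular $EY_{\nu_0}(u)=\lim EY_0^\delta(u)=0$, so events of the second kind contribute nothing to the limit. With \eqref{zoom}, this proves the first part of \eqref{goal}. Finally, a common local minimum of $B_0$ and $B_0'$ would be a corner of the convex hull of $(B_0,B_0')$ over some rational interval. This pair is an invertible linear image of a planar Brownian motion, so (F3) gives $T_0\neq T_t'$ almost surely. The second part of \eqref{goal} follows in the same way.
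\end{proof}

\subsection*{Reduction to the Gaussian model}
We now condition on $\mathcal{G}$. Fix a sequence of realizations for which the bound in (C3) holds and the conditional probability of $\max_i|y_i|\leq\omega$ tends to 1. The limits do not depend on this sequence, so they also hold unconditionally. When $\max_i|y_i|\leq\omega$ and $n$ is large, $M_c=0$ for $|c|>\omega$. We therefore restrict the integral in Lemma \ref{levels} to $|c|\leq\omega$, and keep the notation $L_n$.

An event is \emph{overwhelmingly likely} if its probability is $1-O(n^{-k})$ for every $k$. We write $\Xi=\tO(b)$ if $|\Xi|\leq\omega^Cb$ is overwhelmingly likely, uniformly in the parameters involved. All variables below have moments of polynomial size in $n$. Such bounds thus pass to expectations, to integrals over parameters, and to maxima over polynomially many parameter values. Throughout, $\Delta=\beta-\beta_0$.

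Put $\xi_i=\psi(\epsilon_i)$, $\mu_i(c)=E\psi(y_i-c)$, $\zeta_i(c)=\psi(y_i-c)-\mu_i(c)$ and $e_i=G(s_i)-c$. By (C1), the $\xi_i$ are i.i.d. with mean 0 and variance $\sigma^2$, $\mu_i(c)$ has the sign of $e_i$, and
\begin{gather}
\mu_i(c)=a_ie_i+O(e_i^2),\qquad\min(|e_i|,1)/C\leq|\mu_i(c)|\leq C|e_i|,\label{mu}\\
|\zeta_i(c)-\xi_i|\leq2,\qquad\var\{\zeta_i(c)-\xi_i\}+|\var\zeta_i(c)-\sigma^2|\leq C|e_i|.\label{zeta}
\end{gather}
The class $\mathcal{A}$ selects at most $n^C$ subsets of the design. By Hoeffding's inequality, it is overwhelmingly likely that
\begin{equation}\label{noise}
\Big|\sum_i\zeta_i(c)I\{(s_i,w_i)\in A\}\Big|\leq\omega N(A)^{1/2}\quad\text{for all }A\in\mathcal{A},\ c\in\R .
\end{equation}
In the quantile case, uniformity in $c$ follows by monotonicity from a grid of $n+1$ values on which $\sum_i\mu_i(c)$ changes by at most 1 at each step. In the least squares case, $\zeta_i(c)$ does not depend on $c$.

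Define
\[
h(s)=\{nd(s)^\kappa\}^{-1/3},\qquad r(s)=\omega^3h(s),\qquad d_n=\omega^4n^{-1/(\kappa+3)},\qquad\mathcal{S}=[d_n,1-d_n].
\]
On $\mathcal{S}$ we have $h\geq n^{-1/3}$, $nfh^3\asymp1$ and $r\leq d/\omega$; we often omit the argument $s$.

\begin{proposition}\label{local}
On the event \eqref{noise}, for large $n$,

(i) $L_n(\beta)>L_n(\beta_0)$ whenever $|\Delta|>\omega^2n^{-1/3}$;

(ii) $\sup_\beta\int_{|c|\leq\omega,\,c\notin G(\mathcal{S})}|M_c(\beta)|\,dc\leq\omega^C$;

(iii) for $s\in\mathcal{S}$ and $|\Delta|\leq\omega^2n^{-1/3}$, every minimizer of $S_{G(s)}(\beta,\cdot)$ satisfies $|x-s|\leq r(s)/2$.
\end{proposition}

\begin{proof}
Let $\mathcal{D}$ be the symmetric difference of the two half-spaces in $S_c(\beta,x)$, and let $\mu=ES_c(\beta,x)$. Then $\mu$ is the sum of $|\mu_i(c)|$ over the design points in $\mathcal{D}$. For $0<b\leq1$, let $N_c(b)=\#\{i:|e_i|\leq b\}$. By \eqref{mu}, $N(\mathcal{D})\leq N_c(b)+C\mu/b$. Hence \eqref{noise} gives
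\begin{equation}\label{basic}
S_c(\beta,x)\geq\mu-2\omega N(\mathcal{D})^{1/2}\geq\mu/2-C\omega^2\{N_c(b)^{1/2}+1/b\}.
\end{equation}

(i) With $b=n^{-1/3}$, the last term is at most $C\omega^2n^{1/3}$ for every $c$. Let $c=G(s)$ with $s\in[1/3,2/3]$. By (C3), $N(A)\geq(n/2)\int_A\pi-C\omega^2$ on $\mathcal{A}$. Applying this to the two pieces of $\mathcal{D}\cap\{|s'-s|>l\}$ and integrating over $l$, we get
\[
C\mu\geq n\int_{\mathcal{D}}|s'-s|\,\pi(s',w)\,ds'dw-C\omega^2 .
\]
Put $l_0=\varepsilon\min(|\Delta|,1)$ for a small constant $\varepsilon$. The set $\{w:|x-s-w^\top\Delta|\leq l_0\}$ has $\pi(s,\cdot)$-measure at most $C\varepsilon\leq f(s)/2$. For every other $w$, the section of $\mathcal{D}$ contains an interval of length $l_0$ with endpoint $s$. By (C4), the integral is at least $f(s)l_0^2/4-Cl_0^3\geq\min(|\Delta|^2,1)/C$. Since $M_c(\beta_0)\leq0$, integrating \eqref{basic} over $c$ gives
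$L_n(\beta)-L_n(\beta_0)\geq n\min(|\Delta|^2,1)/C-C\omega^3n^{1/3}$, and (i) follows.

(ii) Suppose $c\notin G(\mathcal{S})$ is within $d_n$ of $G([0,1])$. Only $\tO(nd_n^{\kappa+1})=\tO(d_n^{-2})$ indices lie within $Cd_n$ of 0 or 1. Taking $b=d_n$ in \eqref{basic} for the lower bound, and $x=\pm\infty$ for the upper bound, gives $|M_c|\leq\omega^C/d_n$. These $c$ have total length $O(d_n)$. If $c$ is at distance $l>d_n$ from $G([0,1])$, take $b=\min(l,1)/2$ to get $-C\omega^2/\min(l,1)\leq M_c\leq0$. Integration gives (ii).

(iii) With $b=h$, the last term of \eqref{basic} is at most $C\omega^2/h$. Note that $|\Delta|\leq\omega^2h=r/\omega$. If $|x-s|\geq r/2$, then $\mathcal{D}$ contains all points with $r/8\leq|s_i-s|\leq r/4$ on one side of $s$. So $\mu\geq nfr^2/C\geq\omega^6/(Ch)$. At $x=s$ we have $\mathcal{D}\subset\{|s'-s|\leq\omega^2h\}$, so $S_{G(s)}(\beta,s)\leq C\omega^4/h$. Comparing the two bounds proves (iii).
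\end{proof}

For $s\in\mathcal{S}$ and $|\Delta|\leq\omega^2n^{-1/3}$, let $\tilde M_s(\beta)$ be the minimum of $S_{G(s)}(\beta,x)$ over $|x-s|\leq r(s)/2$. Put $\Lambda_s(\beta)=G'(s)\{\tilde M_s(\beta)-\tilde M_s(\beta_0)\}$. It depends only on the observations with $|s_i-s|\leq r(s)$. By Proposition \ref{local},
\begin{equation}\label{reduce}
L_n(\beta)-L_n(\beta_0)=\int_{\mathcal{S}}\Lambda_s(\beta)\,ds+\tO(1).
\end{equation}

\begin{proposition}\label{mean}
Uniformly in $|\Delta|\leq\omega^2n^{-1/3}$,

(i) $E\int_{\mathcal{S}}\Lambda_s(\beta)\,ds=n\Delta^\top H_n\Delta/2+\tO(1)$, where $H_n=H+O(d_n)$;

(ii) $\int_{\mathcal{T}}\{\Lambda_s(\beta)-E\Lambda_s(\beta)\}\,ds=\tO\{n^{1/3}(|\mathcal{T}||\Delta|)^{1/2}+1\}$ for each measurable $\mathcal{T}\subset\mathcal{S}$ with Lebesgue measure $|\mathcal{T}|$.
\end{proposition}

\begin{proof}
(i) Fix $s$ and put $c=G(s)$. The window $|s_i-s|\leq r$ contains $\tO(h^{-2})$ points. By \eqref{mu} and (C2), for $|x-s|\leq r/2$,
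\[
ES_c(\beta,x)=G'(s)\sum_ia_i|s_i-s|I\{(s_i,w_i)\in\mathcal{D}\}+\tO(1).
\]
Apply (C3) to the pieces of $\mathcal{D}\cap\{|s'-s|>l\}$ and integrate over $l\leq r$. This replaces the sum by $n\int_{\mathcal{D}}|s'-s|\pi_a$, with error $\tO(r/h)=\tO(1)$. By (C4), replacing $\pi_a(s',w)$ by $\pi_a(s,w)$ costs $O(nfr^3/d)=\tO(1/d)$. What remains is $(n/2)G'(s)\int(x-s-w^\top\Delta)^2\pi_a(s,w)\,dw$. With $x_0=s+\bar w(s)^\top\Delta$, we obtain
\begin{equation}\label{drift}
ES_c(\beta,x)=\frac n2G'(s)\big\{\bar a(s)f(s)(x-x_0)^2+\Delta^\top V(s)\Delta\big\}+\tO(1/d).
\end{equation}

The centered process $S_c(\beta,x)-ES_c(\beta,x)$ is its value at $x_0$, which has mean 0, plus a two-sided random walk whose steps are the independent variables $\zeta_i(c)$. Let $v(x)$ be the variance of the walk at $x$, given the sign of $x-x_0$. By \eqref{zeta}, (C3) and (C4), respectively,
\[
v(x)-\sigma^2nf(s)(x-x_0)=\tO(r/h^2)+\tO(1/h)+O(nfr^2/d)=\tO\{1/(hd)\}.
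\]
Replacing $x-x_0$ by $v(x)/(\sigma^2nf)$ in \eqref{drift} therefore costs $\tO(nf\cdot h\cdot h^2/d)=\tO(1/d)$. By (F4), the walk can be coupled with $B\{v(x)\}$ up to $\tO(1)$, where $B$ is a two-sided Brownian motion. By (C3) there are $\tO(1)$ tied indices at any value, so the gaps in the range of $v$ are $\tO(1)$. This range extends beyond $\pm\omega^2h^{-2}$. By \eqref{tail} and scaling, it is overwhelmingly likely that the minimizer in the next display lies between these two values. Taking expectations,
\[
E\tilde M_s(\beta)=\frac n2G'(s)\Delta^\top V(s)\Delta+E\min_{v\in\R}\Big\{B(v)+\frac{G'(s)\bar a(s)}{2\sigma^4nf(s)}v^2\Big\}+\tO(1/d).
\]
The middle term does not depend on $\beta$, and $\int_{\mathcal{S}}ds/d(s)=O(\log n)$. This proves (i) with $H_n=\int_{\mathcal{S}}G'(s)^2V(s)\,ds$.

(ii) The difference $S_c(\beta,x)-S_c(\beta_0,x)$ involves only points with $|s_i-x|\leq|\Delta|$. Their number is $\tO(b^2)$, where $b(s)^2=nf(s)|\Delta|+1$. Its centered part is $\tO(b)$ by \eqref{noise}, and its mean is $\tO(rb^2)=\tO(b)$. Both bounds are uniform in $x$, so $\Lambda_s(\beta)=\tO\{b(s)\}$. Cut $\mathcal{S}$ into consecutive intervals $I$ whose lengths are comparable to the local value of $r$. The integrals of $\Lambda_s(\beta)$ over the sets $I\cap\mathcal{T}$ form a sequence with a bounded range of dependence. Their squares are $\tO(\int_{I\cap\mathcal{T}}hb^2)$. Truncation and Hoeffding's inequality bound the centered sum by $\tO\{(\int_{\mathcal{T}}hb^2)^{1/2}+1\}$. Finally, $hb^2\leq C(n^{2/3}|\Delta|+1)$.
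\end{proof}

The argument at the start of (ii) also shows that
\begin{equation}\label{grid}
\sup_{|\beta-\beta'|\leq1/n}|L_n(\beta)-L_n(\beta')|=\tO(1),
\end{equation}
since a slab of width $2/n$ contains $\tO(1)$ design points by (C3), and $|\mu_i(c)|\leq C\omega$.

To construct the Gaussian approximation, put
\[
\theta=1/(30p),\qquad\lambda=\theta/2,\qquad\gamma=\lambda/(\kappa+1),\qquad\ell=n^{-1/3+\lambda}.
\]
Take a maximal family of consecutive disjoint intervals $J$ of length $\ell$ in $[n^{-\gamma},1-n^{-\gamma}]$. Let $s_J$ be the center of $J$ and $h_J=\{nf(s_J)\}^{-1/3}$. Let $J^\circ$ be $J$ with a piece of length $\ell n^{-\lambda/2}$ removed at each end. On these intervals $r=\tO(n^{-1/3+\lambda/3})$. So for $s\in J^\circ$, $\Lambda_s(\beta)$ depends only on the observations with $s_i\in J$.

\begin{proposition}\label{couple}
On an extended probability space there are independent processes $\bar Y_J$, defined as in Lemma \ref{gauss} with
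\[
\nu=\nu_{s_J},\qquad\alpha=G'(s_J)\bar a(s_J)/\sigma,\qquad\delta=n^{-4/9}/h_J,\qquad L=|J^\circ|/h_J,
\]
such that $\mathbb{Z}_n(u)=\sum_J\sigma G'(s_J)f(s_J)^{1/3}|J^\circ|^{1/2}\bar Y_J(u)$ satisfies, for every fixed $C_1$,
\[
\sup_{|u|\leq\omega^{C_1}}\big|n^{-1/9}\{L_n(\beta_0+n^{-4/9}u)-L_n(\beta_0)\}-u^\top Hu/2-\mathbb{Z}_n(u)\big|=o_p(1).
\]
\end{proposition}

\begin{proof}
Cover the unit ball of $\R^p$ by $O(n^{p\theta})$ disjoint cubes $A$ of side $n^{-\theta}$, with centers $w_A$. For each $J$ and $A$, order the design points in $J\times A$ by $s_i$. Use (F4) to couple the partial sums of their $\xi_i$ with $\sigma$ times a Brownian motion, independently over $(J,A)$. By (C3) and (C4), uniformly in $x\in J$, the number of these points with $s_i\leq x$ is
\[
n(x-\inf J)\int_A\pi(s_J,w)\,dw+\tO\{(n\ell)^{1/2}+n^{1+\gamma}\ell^2\},
\]
and the error is $\tO(n^{1/3+2\lambda+\gamma})$. Run each Brownian motion on the clock given by the leading term. By adding independent components, extend these processes to a white noise $W_J$ on $\R\times\R^p$ with intensity $n\pi(s_J,w)\,ds\,dw$. The Brownian modulus of continuity shows that each partial sum differs from the corresponding value of $\sigma W_J$ by $\tO(n^{1/6+\lambda+\gamma/2})$. Over all cubes these errors total $\tO(n^{5/18-\theta/2})$, because $p\theta+\lambda+\gamma/2+\theta/2<1/9$.

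Fix $\Delta=n^{-4/9}u$ with $|u|\leq\omega^{C_1}$, and $s\in J^\circ$. Define
\[
S_s^*(\beta,x)=\sigma\int\{I(s'+w^\top\Delta\leq x)-I(s'\leq s)\}W_J(ds',dw)+\frac n2G'(s_J)\bar a(s_J)f(s_J)(x-s)^2 .
\]
We claim that
\begin{equation}\label{close}
\sup_{|x-s|\leq r/2}|S_{G(s)}(\beta,x)-S_s^*(\beta,x)|=\tO(n^{5/18-\theta/2}).
\end{equation}
There are three errors in addition to the coupling error above. First, by \eqref{drift}, (C2) and (C4), the two means differ by $\tO(n^\gamma+nfh|\Delta|+nfh^2\ell n^\gamma)=\tO(n^{2/9})$. Second, by \eqref{zeta} and Bernstein's inequality, replacing $\zeta_i(c)$ by $\xi_i$ costs $\tO\{(nfr^2)^{1/2}\}=\tO(n^{1/6})$. Third, we replace $w^\top\Delta$ by $w_A^\top\Delta$ on each cube $A$. This changes the indicator only on a slab of width $C|\Delta|n^{-\theta}$, which contains $\tO(n^{5/9-\theta})$ points. Hoeffding's inequality bounds the effect on the sum by $\tO(n^{5/18-\theta/2})$, and Gaussian tail bounds do the same for $W_J$. The bounds are uniform in $x$, since the sums take $O(n)$ values as $x$ varies and the Gaussian terms can be discretized with mesh $1/n$. This proves \eqref{close}.

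Let $M_s^*(\beta)=\min_{x\in\R}S_s^*(\beta,x)$ and $\Lambda_s^*(\beta)=G'(s_J)\{M_s^*(\beta)-M_s^*(\beta_0)\}$. Rescaling the index axis by $h_J$ turns $S_s^*$ into $\sigma/h_J$ times the criterion of Lemma \ref{gauss}, up to a term free of $\beta$ and $x$. Consequently,
\[
n^{-1/9}\sum_J\int_{J^\circ}\Lambda_s^*(\beta)\,ds=\mathbb{Z}_n(u),\qquad E\Lambda_s^*(\beta)=0 .
\]
By \eqref{tail} and \eqref{close}, $\int_{J^\circ}\{\Lambda_s(\beta)-\Lambda_s^*(\beta)\}\,ds=\tO(\ell n^{5/18-\theta/2})$. These integrals are independent over $J$, and there are at most $1/\ell$ of them. Their centered sum is thus $\tO(\ell^{1/2}n^{5/18-\theta/2})=\tO(n^{1/9-\theta/4})$. The rest of $\mathcal{S}$ has measure $O(n^{-\gamma}+n^{-\lambda/2})$, so by Proposition \ref{mean}(ii) its centered contribution is $\tO(n^{1/9-\gamma/4})$. Together with \eqref{reduce} and Proposition \ref{mean}(i), the difference in the statement is $\tO(n^{-\gamma/4})$ for each fixed $u$.

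It remains to make this uniform. By Lemma \ref{gauss}(i) and the Marcinkiewicz--Zygmund inequality,
\begin{equation}\label{holder}
\|\mathbb{Z}_n(u)-\mathbb{Z}_n(v)\|_q\leq C_q|u-v|^{1/2}\quad\text{for }|u|,|v|\leq2\omega^{C_1}.
\end{equation}
Take a union bound over a grid of mesh $n^{-5/9}$ in $u$. Between grid points, use \eqref{grid} for $L_n$, and Kolmogorov's continuity criterion with \eqref{holder} for $\mathbb{Z}_n$.
\end{proof}

\subsection*{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{main}]
(i) In Proposition \ref{couple}, $\delta\to0$ and $L\to\infty$ uniformly in $J$. By (C2) and (C4), $\nu_s$, $f(s)$ and $G'(s)\bar a(s)$ are continuous on $(0,1)$. Lemma \ref{gauss}(i)--(ii) and dominated convergence give
\[
\cov\{\mathbb{Z}_n(u),\mathbb{Z}_n(v)\}\to\Gamma\sigma^2\int_0^1G'(s)^2f(s)^{2/3}\Big\{\frac{G'(s)\bar a(s)}{\sigma}\Big\}^{-2/3}K_{\nu_s}(u,v)\,ds=\Sigma(u,v).
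\]
The fourth moments of the independent summands of $\mathbb{Z}_n(u)$ total $O(\ell)$, so Lyapunov's theorem applies. Tightness follows from \eqref{holder}. Thus $\mathbb{Z}_n\Rightarrow\mathbb{Z}$, and Proposition \ref{couple} gives the convergence of the profile loss.

Passing to the limit in \eqref{shear} gives $E\{\mathbb{Z}(u)-\mathbb{Z}(v)\}^2=\Sigma(u-v,u-v)$. Hence the increments are stationary and $\Sigma(u,u)$ is even. By scaling, $Y_\nu(bu)$ has the law of $b^{1/2}Y_\nu(u)$ for $b>0$. Taking $x=0$ in \eqref{Ynu} gives $Y_\nu(u)\leq\int X(-w^\top u)\,\nu(dw)+R(0,u)$. If $\nu$ has a density and $u\neq0$, then $R(0,u)$ is a non-degenerate normal variable independent of $X$. So $\pr\{Y_\nu(u)<0\}>0$, and $\Sigma(u,u)>0$.

(ii) By \eqref{reduce}, Proposition \ref{mean} and \eqref{grid}, it is overwhelmingly likely that
\[
L_n(\beta)-L_n(\beta_0)\geq n|\Delta|^2/C-\omega^C(n^{1/3}|\Delta|^{1/2}+1)\quad\text{for all }|\Delta|\leq\omega^2n^{-1/3}.
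\]
Since $L_n(\hat\beta_n)\leq L_n(\beta_0)$, this and Proposition \ref{local}(i) show that $\hat u_n=n^{4/9}(\hat\beta_n-\beta_0)$ satisfies $|\hat u_n|\leq\omega^{C_1}$ with probability tending to 1, for some $C_1$. Chaining in \eqref{holder} gives $E\sup_{|u|\leq b}|\mathbb{Z}_n(u)|\leq Cb^{1/2}$ for $b\leq2\omega^{C_1}$. By Proposition \ref{couple}, for large $k$,
\[
\pr(|\hat u_n|>2^k)\leq\sum_{j\geq k:\,2^j\leq\omega^{C_1}}\pr\Big\{\sup_{|u|\leq2^{j+1}}|\mathbb{Z}_n(u)|\geq4^j/C\Big\}+o(1)\leq C2^{-3k/2}+o(1).
\]
Hence $\hat u_n$ is tight. The same bound shows that $\mathbb{L}(u)\to\infty$ almost surely as $|u|\to\infty$. A continuous Gaussian process with non-degenerate increments has almost surely at most one minimizer \citep[Lemma 2.6]{KP1990}, so $\hat u$ is well defined. On any ball, $n^{4/9}(Q-\beta_0)$ coincides with $\mathcal{C}$ for large $n$. Both limits now follow from (i) and the argmax continuous mapping theorem. Along a ray of $\mathcal{C}$, $\mathbb{Z}$ is a non-zero multiple of a Brownian motion. So $\mathbb{L}$ takes negative values arbitrarily close to 0, which gives $\mathbb{L}(\hat u)<0$ and $\hat u\neq0$.

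(iii) The field $\mathbb{Z}(-\cdot)$ has the law of $\mathbb{Z}$, so $\hat u$ is symmetric. For $p=1$ the formula follows by Brownian scaling. To obtain a density we use a Cameron--Martin argument similar to that of \citet{CCJN2025}. By (i) and Schoenberg's theorem, $\exp\{-\Sigma(u,u)\}$ is the characteristic function of a symmetric 1-stable law. Therefore $\Sigma(u,u)=\int|\vartheta^\top u|\,m(d\vartheta)$ for a finite measure $m$ on the unit sphere \citep[Section 2.4]{ST1994}. The matrix $\int\vartheta\vartheta^\top m(d\vartheta)$ is invertible, since $\Sigma(u,u)>0$ for $u\neq0$.

We may thus represent $\mathbb{Z}(u)$ as the integral of $I(x\leq\vartheta^\top u)-I(x\leq0)$ against a white noise with intensity $m(d\vartheta)\,dx$. Shifting this noise by the function $\vartheta^\top v\,I(|x|\leq b)$ adds $v^\top\{\int\vartheta\vartheta^\top m(d\vartheta)\}u$ to $\mathbb{Z}(u)$ on $|u|\leq b$. So on each ball, the law of $\mathbb{L}(u)-v^\top Hu$ tends to that of $\mathbb{L}$ in total variation as $v\to0$. By the stationarity of the increments, the minimizer of $\mathbb{L}(u)-v^\top Hu$ over $\R^p$ has the law of $\hat u+v$. Letting $b\to\infty$, the law of $\hat u+v$ tends to that of $\hat u$ in total variation. The law of $\hat u$ is then a total variation limit of its convolutions with smooth kernels, and so it has a density.
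\end{proof}

\begin{proof}[Proof of Theorem \ref{ci}]
(i) For method (a), let $U_i$ be the conditional distribution function of $y_i$ evaluated at $y_i$. Given $\mathcal{G}$, the $U_i$ are i.i.d. uniform, and $\xi_i=\tau_j-I(U_i<\tau_j)$ at level $\tau_j$. The intervals $J$ and the scales $h_J$ are the same at every level. In Proposition \ref{couple}, use the Kiefer coupling in (F4) for all $k$ levels at once. For $\tau_j<\tau_l$, the resulting white noises have correlation
\[
\varrho=\Big\{\frac{\tau_j(1-\tau_l)}{\tau_l(1-\tau_j)}\Big\}^{1/2}<1 .
\]
By Lemma \ref{gauss}(iii) and dominated convergence, the cross-covariances of the $k$ processes $\mathbb{Z}_n$ tend to 0. The proof of Theorem \ref{main} then gives their joint convergence to independent Gaussian fields, and the joint convergence of the minimizers. For method (b), the estimators are independent given $\mathcal{G}$, and their conditional limit laws are non-random.

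(ii) By Theorem \ref{main}(iii), the limit of each $n^{4/9}e^\top(\hat\beta_{n,j}-\beta_0)$ is positive with probability $1/2$ and negative with probability $1/2$. The interval misses $e^\top\beta_0$ exactly when all $k$ differences are positive or all are negative. By (i), the probability of this tends to $2^{1-k}$. The bound on the length follows from tightness.
\end{proof}

\begin{proof}[Proof of Proposition \ref{design}]
Let $m=\lceil\log^2n\rceil$. Separately for each $i$, replace the innovations $\eta_j$ with $j\leq i-m$ by fresh independent copies. The new sequence has the same marginal laws, and its terms are independent within each residue class modulo $m$. With probability tending to 1, it differs from the original sequence by at most $n^{-2}$ at every $i$.

Discretize the directions and offsets of half-spaces with mesh $1/n$. This gives a family of $n^C$ polyhedra such that, on the bounded support, each $A\in\mathcal{A}$ lies between two members of the family, with margins of at least $n^{-2}$ and with volumes differing by $O(1/n)$. It therefore suffices to prove the bound for the new sequence and for sets $A$ in this family. By the piecewise Lipschitz condition, the expectations of the two sums are $n\int_A\pi+O(1)$ and $n\int_A\pi_a+O(1)$. Bernstein's inequality in each residue class and a union bound show that, with probability tending to 1, all the deviations are at most $Cm\log n\,\{(n\int_A\pi)^{1/2}+1\}$. Since $\omega\geq\log^4n$, (C3) follows.
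\end{proof}

\end{document}
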